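\documentclass[a4paper,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\CH}{CH}
\newcommand*{\prim}{\mathrm{prim}}
\newcommand*{\ZZ}{\mathbb{Z}}
\newcommand*{\QQ}{\mathbb{Q}}
\newcommand*{\RR}{\mathbb{R}}
\newcommand*{\CC}{\mathbb{C}}
\newcommand*{\PP}{\mathbb{P}}
\newcommand*{\Ccal}{\mathcal{C}}
\newcommand*{\Ecal}{\mathcal{E}}
\newcommand*{\Hcal}{\mathcal{H}}
\newcommand*{\Kcal}{\mathcal{K}}
\newcommand*{\Lcal}{\mathcal{L}}
\newcommand*{\Ocal}{\mathcal{O}}
\newcommand*{\Scal}{\mathcal{S}}
\newcommand*{\Xcal}{\mathcal{X}}
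\newcommand*{\Ycal}{\mathcal{Y}}
\newcommand*{\Zcal}{\mathcal{Z}}
\newcommand*{\Mt}{\widetilde{M}}
\newcommand*{\ext}[1]{{\textstyle\bigwedge^{#1}}}
\let\ol\overline

\begin{document}

\title{On the density of hypersurfaces with non-torsion Griffiths group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that among the smooth complex hypersurfaces of dimension $n\ge3$ and degree $d\ge6n-13$,
those whose Griffiths group of $1$-cycles has positive rank are dense.
For $n\ge6$, the rank attained on a dense subset tends to infinity with $d$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{griffiths}, Griffiths found on a very general quintic threefold a homologically trivial $1$-cycle
none of whose non-zero multiples is algebraically equivalent to zero.
Thus the group $\Griff_1(X)$ of homologically trivial $1$-cycles modulo algebraic equivalence need not be torsion.
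Clemens \cite{clemens} later showed that it has infinite rank in this example.

Such cycles are expected to disappear when the degree grows.
By a theorem of Green and Voisin \cite{green-aj}, the Abel--Jacobi map of a very general hypersurface of degree $d\ge6$ in $\PP^4$ has torsion image.
In any dimension $n\ge3$, a conjecture of Nori \cite[Conjecture~7.2.5]{nori} predicts that
a very general hypersurface $X\subset\PP^{n+1}$ of large degree satisfies $\CH_1(X)\otimes\QQ=\QQ$, and hence $\Griff_1(X)\otimes\QQ=0$.
These statements are modelled on the Noether--Lefschetz theorem for curves on surfaces in $\PP^3$.

For surfaces, it is known that the exceptions to the Noether--Lefschetz theorem are dense.
This was proven by Ciliberto, Harris, and Miranda for the Zariski topology and by Green for the Euclidean topology, see \cite{chm}.
It is natural to ask whether the same holds for $1$-cycles in higher dimension,
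or whether $\Griff_1(X)\otimes\QQ$ could vanish on a non-empty open set of hypersurfaces.
The cohomology of $X$ does not see these exceptions: the group $H^{2n-2}(X,\ZZ)$ is always cyclic, and for $n\ge4$ the relevant intermediate Jacobian is zero.

Non-torsion classes in Griffiths groups with trivial Abel--Jacobi invariant were first constructed by Nori \cite{nori}, see also \cite{albano-collino}.
They are restrictions of cycles on an ambient variety, so this construction is not available for hypersurfaces in projective space.
Griffiths groups of hypersurfaces were studied by S.~Saito \cite{saito} by means of higher normal functions.
The most accessible cycles there are differences of lines, but for $d\ge2n$ the hypersurfaces containing a line form a proper closed subset.
We are not aware of an earlier density result in large degree, even for the Zariski topology.

We answer the question in every dimension, under a linear bound on the degree.
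\begin{theorem}\label{thm:main}
Let $n\ge3$ and $d\ge6n-13$, and put
\[ m=\left\lfloor\frac{n+2}4\right\rfloor\;,\qquad r=\binom{d-2n+1+m}{m-1}\ge1\;. \]
Then the smooth hypersurfaces $X\subset\PP^{n+1}$ of degree $d$ with
\[ \dim_\QQ\bigl(\Griff_1(X)\otimes\QQ\bigr)\ge r \]
are dense, for the Euclidean topology, in the space of all hypersurfaces of degree $d$.
\end{theorem}
In particular, for $1$-cycles on hypersurfaces, ``very general'' cannot be weakened to ``general'' in Nori's conjecture.
We have $r=1$ for $n\le5$ and $r=d-2n+3$ for $6\le n\le9$, and in general $r$ grows like $d^{m-1}$.
Some linear bound on $d$ is necessary, because for $d\le n+1$ the hypersurface is Fano
and $\Griff_1(X)$ is torsion by the decomposition of the diagonal \cite{bloch-srinivas}.
Our bound is therefore optimal for $n=3$. For $n\ge4$, we make no claim in the range $n+2\le d<6n-13$.

Our cycles are divisors of degree zero on surfaces $S=X\cap\PP^3$, and they exist on a dense set by Green's infinitesimal criterion \cite[Section~5]{chm}.
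Producing $1$-cycles from Noether--Lefschetz loci and detecting them by infinitesimal invariants
is the strategy of Voisin's work on Calabi--Yau threefolds \cite{voisin-cy}, and for $n=3$ our argument stays close to hers.
In higher dimension, we use invariants of the kind considered in \cite{nori}, \cite{voisin-zero}, \cite{saito}, and \cite{voisin-alg}.
They lie in Koszul cohomology groups formed with the tangent space $V$ of the Noether--Lefschetz locus.

The difficulty is that $V$ has codimension of order at least $d^3$ in the space of polynomials of degree $d$,
whereas Green's vanishing theorem \cite{green-nl} would require a codimension which is at most linear in $d$.
What is new in this paper is a substitute for that theorem, Proposition~\ref{prop:boundary}.
It rests on the observation that the kernel bundle of $V$, although its Castelnuovo--Mumford regularity is of order $d$,
differs from a $1$-regular complex only by a sheaf with three-dimensional support.
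This holds whenever the surjectivity required by Green's criterion is already true one degree lower.
To verify the latter, we take a power of a strong Lefschetz element on the Fermat surface, as was done for Green's criterion itself in \cite[Section~4]{paulsen}.

Section~\ref{sect:criteria} contains the construction of the cycles and a criterion for their non-triviality.
In Section~\ref{sect:koszul}, we express the hypotheses of both in terms of polynomials, which reduces Theorem~\ref{thm:main} to Proposition~\ref{prop:main}.
The algebraic tools are developed in Section~\ref{sect:preparations}, and Section~\ref{sect:proof} proves Proposition~\ref{prop:main} in three steps.

All varieties are defined over $\CC$. A property holds for a very general point if it holds outside a countable union of proper closed subvarieties.
We fix $n,d,m,r$ as in Theorem~\ref{thm:main} and note that $d\ge2n-1$. We write $c=n-2$ and $\PP=\PP^{n+1}$,
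and we denote the homogeneous coordinate rings of $\PP$ and $\PP^3$ by $A=\bigoplus A_k$ and $E=\CC[x_0,\ldots,x_3]=\bigoplus E_k$.

\section{Two Infinitesimal Criteria}\label{sect:criteria}

We begin by choosing the linear sections which will carry our cycles.
\begin{lemma}\label{lemma:planes}
There are three-dimensional linear subspaces $\Lambda_1,\ldots,\Lambda_r\subset\PP$ such that the restriction map
\[ A_e\to\bigoplus_{j=1}^rH^0(\Lambda_j,\Ocal(e)) \]
is surjective for all $e\ge d-2n+2$.
\end{lemma}
\begin{proof}
The space of forms of degree $d-2n+2$ in $m$ variables has dimension $r$.
Hence there are vectors $v_1,\ldots,v_r\in\CC^m$ imposing independent conditions on forms of this degree, and then also on forms of any larger degree $e$.
Put $\Lambda_j=\PP(\CC^4\otimes v_j)\subset\PP(\CC^4\otimes\CC^m)\subset\PP$.
If $g$ and $h$ are forms of degree $e$ on $\CC^4$ and $\CC^m$, there is a form of degree $e$ on $\CC^4\otimes\CC^m$ with value $g(x)h(v)$ at $x\otimes v$.
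Taking $h$ to vanish at all but one of the $v_j$ gives the claim.
\end{proof}

Let $U\subset A_d$ be the non-empty Zariski open set of polynomials $F$ for which $X=\{F=0\}$ is smooth and all $S_j=X\cap\Lambda_j$ are smooth surfaces.
The groups $\bigoplus_jH^2_\prim(S_j)$ form a variation of Hodge structure of weight $2$ on $U$.
Let $\Hcal\to U$ be the total space of the algebraic vector bundle of its $(1,1)$-parts.
A point of $\Hcal$ is a pair $(F,\lambda)$, where $\lambda=(\lambda_1,\ldots,\lambda_r)$ and $\lambda_j\in H^{1,1}_\prim(S_j)$.
It determines the infinitesimal period map and its kernel
\[ \ol\nabla(\lambda)\colon A_d\to\bigoplus_{j=1}^rH^2(S_j,\Ocal_{S_j})\;,\qquad V=\ker\ol\nabla(\lambda)\;. \]
For a morphism $B\to U$, we denote the induced families over $B$ by $\Scal_j\subset\Xcal$.
We use Green's density criterion in the following form.

\begin{proposition}[Green]\label{prop:green}
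Let $\Hcal^\circ\subset\Hcal$ be a non-empty Zariski open subset, invariant under rescaling $\lambda$, on which $\ol\nabla(\lambda)$ is surjective.
Let $U'\subset U$ be a non-empty Euclidean open subset.
Then there exist a smooth variety $B$, a morphism $B\to U$, line bundles $\Lcal_j$ on $\Scal_j$, and a non-empty Euclidean open subset $B^\circ\subset B$
such that for every $b\in B^\circ$:
\begin{enumerate}
\item the image $F$ of $b$ lies in $U'$;
\item the classes $\lambda_j=c_1(\Lcal_j|_{S_j})$ are primitive and $(F,\lambda)\in\Hcal^\circ$;
\item the differential of $B\to U$ maps $T_{B,b}$ isomorphically onto $V$.
\end{enumerate}
\end{proposition}
\begin{proof}
The image of $\Hcal^\circ$ in $U$ meets $U'$, and the real classes are Zariski dense in each fibre of $\Hcal$.
So $\Hcal^\circ$ contains a pair $(F,\lambda)$ with $F\in U'$ and $\lambda$ real.
Trivialize the local system near $F$. By \cite[Lemma~5.21]{voisin-book}, the surjectivity of $\ol\nabla(\lambda)$ implies that the resulting map
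from the bundle of real $(1,1)$-classes to $\bigoplus_jH^2_\prim(S_j,\RR)$ is a submersion at $(F,\lambda)$.
After moving $(F,\lambda)$ slightly and rescaling, we may thus assume that $\lambda$ is integral.

Near $F$, the locus where $\lambda$ remains of type $(1,1)$ is the zero set of a holomorphic section whose differential is $\ol\nabla(\lambda)$.
It is therefore smooth, and its tangent spaces are the corresponding kernels $V$.
By the exponential sequence, the $\lambda_j$ are Chern classes of line bundles over this locus.
Since $H^1(S_j,\Ocal_{S_j})=0$, the relative Picard schemes of the $r$ families of surfaces are unramified over $U$,
and our locus is an analytic open subset of their reduced fibre product.
We take for $B$ a smooth connected \'etale neighbourhood in this fibre product over which universal line bundles exist, and for $B^\circ$ a small ball around the given point.
\end{proof}

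In the situation of Proposition~\ref{prop:green}, let $\Zcal_j\in\CH^{n-1}(\Xcal)$ be the push-forward of $c_1(\Lcal_j)$.
Its restriction to any fibre $X$ is a $1$-cycle of degree zero, which is homologically trivial because $H_2(X,\ZZ)\cong H_2(\PP,\ZZ)$.
We have to show that these $r$ cycles are independent modulo algebraic equivalence on a very general fibre.

For $\Zcal\in\CH^{n-1}(\Xcal)$ and a fibre $X=\Xcal_b$, restricting the class of $\Zcal$ in $H^{n-1}(\Xcal,\Omega^{n-1}_\Xcal)$ gives the \emph{infinitesimal invariant}
\[ \delta_b(\Zcal)\in H^{n-1}\bigl(X,\Omega^{n-1}_\Xcal|_X\bigr)\;. \]
It obstructs algebraic triviality if a neighbouring cohomology group vanishes.
This principle goes back to \cite{nori}, see also \cite{voisin-alg}. We include a proof of the version we need.

\begin{proposition}\label{prop:invariant}
Suppose that for all $b$ in a non-empty Euclidean open subset of $B$, we have $\delta_b(\Zcal)\ne0$ and
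\begin{equation}
H^{n-1}\bigl(X,\Omega^{n-2}_\Xcal|_X\bigr)=0\;. \label{eq:vanishing}
\end{equation}
Then $\Zcal|_{\Xcal_b}$ is not algebraically trivial for very general $b\in B$.
\end{proposition}
\begin{proof}
Otherwise, $\Zcal$ is algebraically trivial on the geometric generic fibre.
The hypothesis is preserved if we replace $B$ by a variety which is \'etale over it.
By spreading out, we may therefore assume that there are a smooth projective family of connected curves $\Ccal\to B$ with sections $\sigma_0,\sigma_1$
and a cycle $\Gamma\in\CH^{n-1}(\Ycal)$ on $\Ycal=\Xcal\times_B\Ccal$ such that $\Zcal=\sigma_1^*\Gamma-\sigma_0^*\Gamma$.

Take $b$ as in the hypothesis and put $C=\Ccal_b$. The exact sequence
\[ 0\to\Omega^{n-1}_\Xcal|_X\boxtimes\Ocal_C\to\Omega^{n-1}_\Ycal|_{X\times C}\to\Omega^{n-2}_\Xcal|_X\boxtimes\Omega_C\to0 \]
splits locally over $C$. By \eqref{eq:vanishing}, it yields an isomorphism
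\[ H^{n-1}\bigl(X,\Omega^{n-1}_\Xcal|_X\bigr)\otimes\Ocal_C\cong R^{n-1}\mathrm{pr}_{C*}\bigl(\Omega^{n-1}_\Ycal|_{X\times C}\bigr)\;. \]
The class of $\Gamma$ thus defines a regular function $\gamma$ on $C$ with values in $H^{n-1}(X,\Omega^{n-1}_\Xcal|_X)$, which must be constant.
Pulling back forms along a section of $\Ycal\to\Xcal$ is left inverse to pulling them back from $\Xcal$ to $\Ycal$,
so $\delta_b(\sigma_i^*\Gamma)=\gamma(\sigma_i(b))$ for $i=0,1$. Hence $\delta_b(\Zcal)=0$, a contradiction.
\end{proof}

\section{Computation of the Invariants}\label{sect:koszul}

Let us first recall Griffiths' description \cite{griffiths} of the cohomology of a smooth surface $S=\{f=0\}\subset\PP^3$ of degree $d$.
Let $R$ be the quotient of $E$ by the partial derivatives of $f$.
The logarithmic tangent bundle $T_{\PP^3}(-\log S)$ is the kernel of the surjection $\Ocal(1)^4\to\Ocal(d)$ given by these derivatives.
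Restriction to $S$ therefore gives maps
\begin{equation}
R_{d+k}=H^1\bigl(\PP^3,T_{\PP^3}(-\log S)(k)\bigr)\to H^1(S,T_S(k))\;,\qquad g\mapsto[g]\;, \label{eq:jacobian}
\end{equation}
which commute with multiplication by polynomials. For $k=0$, this is the Kodaira--Spencer map up to sign.
For $k=d-4$, we have $T_S(k)=T_S\otimes K_S\cong\Omega_S$, and \eqref{eq:jacobian} is an isomorphism onto $H^{1,1}_\prim(S)$.
We identify a primitive $(1,1)$-class $\lambda$ with the linear form
\[ g\mapsto\lambda(g)=\int_S\lambda\cup[g] \]
on $E_{2d-4}$. By Serre duality, $H^3(\PP^3,\Ocal(k))=E_{-k-4}^*$.
In this way, $H^{1,1}_\prim(S)$ becomes the subspace of $H^3(\PP^3,\Ocal(-2d))$ annihilated by the partial derivatives of $f$.
The infinitesimal period map is the cup product with the Kodaira--Spencer class, so up to a non-zero constant it sends $G\in E_d$ to
\[ G\lambda\in H^3(\PP^3,\Ocal(-d))=E_{d-4}^*=H^2(S,\Ocal_S)\;. \]

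Now let $(F,\lambda)\in\Hcal$. By the above, $\ol\nabla(\lambda)$ is the case $k=d$ of the multiplication map
\[ \mu_k\colon A_k\to\bigoplus_{j=1}^rH^3(\Lambda_j,\Ocal(k-2d))\;,\qquad G\mapsto(G\lambda_1,\ldots,G\lambda_r)\;. \]
In particular, $V=\ker\mu_d$. Let $W\cong\CC^{n+2}$ be the space spanned by the partial derivatives with respect to the coordinates of $\PP$.
We define vector bundles $\Ecal$ and $\Kcal$ on $\PP$ by
\[ 0\to\Kcal\to\Ecal=\bigl(W\otimes\Ocal(1)\bigr)\oplus\bigl(V\otimes\Ocal\bigr)\to\Ocal(d)\to0\;, \]
where $w\in W$ is mapped to the derivative $w(F)$ and $G\in V$ to itself. The spaces
\[ C_p(k)=H^0\bigl(\PP,\ext p\Ecal(k)\bigr)=\bigoplus_{a=0}^p\ext aW\otimes\ext{p-a}V\otimes A_{k+a} \]
carry the Koszul differential $\partial=\partial_W+\partial_V\colon C_p(k)\to C_{p-1}(k+d)$, whose two summands contract a factor from $W$ and from $V$, respectively.
Let $H_p$ be the homology of
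\[ C_{p+1}(d-n-2)\to C_p(2d-n-2)\to C_{p-1}(3d-n-2)\;. \]
The exact sequence $0\to\ext{p+1}\Kcal\to\ext{p+1}\Ecal\to\ext p\Kcal(d)\to0$ shows that
\begin{equation}
H_p=H^1\bigl(\PP,\ext{p+1}\Kcal(d-n-2)\bigr)\;. \label{eq:Hp}
\end{equation}
Here and below, twists are applied after exterior or tensor powers.

For each $j$, we fix coordinates $x_0,\ldots,x_3,y_1,\ldots,y_c$ on $\PP$ with $\Lambda_j=\{y_1=\cdots=y_c=0\}$ and call them \emph{adapted} to $\Lambda_j$.
For $\psi\in C_c(2d-n-2)$, let $g\in A_{2d-4}$ be the coefficient of $\frac\partial{\partial y_1}\wedge\cdots\wedge\frac\partial{\partial y_c}$ in $\psi$, and put
\[ \tau_j(\psi)=\lambda_j(g|_{\Lambda_j})\;. \]
Since $\lambda_j$ is annihilated by $V$ and by the derivatives of $F$ with respect to $x_0,\ldots,x_3$, this defines a linear form $\tau_j$ on $H_c$.

\begin{lemma}\label{lemma:translation}
In the situation of Proposition~\ref{prop:green}, let $b\in B^\circ$ and let $(F,\lambda)$ be the corresponding pair.
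\begin{enumerate}
\item If $H_{c-1}=0$, then \eqref{eq:vanishing} holds.
\item If $\tau_1,\ldots,\tau_r\in H_c^*$ are linearly independent, then so are $\delta_b(\Zcal_1),\ldots,\delta_b(\Zcal_r)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $T_{B,b}=V$, the Euler sequence identifies $\Kcal$ with the restriction of $T_{\PP\times B}(-\log\Xcal)$ to $\PP\times\{b\}$. This gives exact sequences
\begin{equation}
0\to\ext p\bigl(T_\PP\oplus(V\otimes\Ocal)\bigr)(-d)\to\ext p\Kcal\to\ext pT_\Xcal|_X\to0\;. \label{eq:log}
\end{equation}
Twisting by $d-n-2$ and using \eqref{eq:Hp} and Serre duality on $X$, we obtain maps
\begin{equation}
H_{p-1}\to H^1\bigl(X,\ext pT_\Xcal|_X\otimes K_X\bigr)=H^{n-1}\bigl(X,\Omega^p_\Xcal|_X\bigr)^*\;. \label{eq:dual}
\end{equation}
For $a\le c$, we have $H^2(\PP,\ext aT_\PP\otimes K_\PP)=H^2(\PP,\Omega_\PP^{n+1-a})=0$. By \eqref{eq:log}, the map \eqref{eq:dual} is thus surjective for $p=c$, which proves (1).

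For (2), we take $p=c+1=n-1$. It suffices to show that the pairing of $\psi\in H_c$ with $\delta_b(\Zcal_j)$ is $\tau_j(\psi)$, up to a non-zero constant.
We drop the index $j$ and use adapted coordinates. The normal bundle of $\Scal$ in $\Xcal$ restricts to $\Ocal_S(1)^c$ on $S$,
and contraction with $dy_1\wedge\cdots\wedge dy_c$ gives a map
\[ \ext{c+1}T_\Xcal|_X\otimes K_X\to T_\Scal|_S\otimes K_S\;. \]
After trivializing $\det V$, this is the restriction of differential forms of degree $\dim B+1$ from $\Xcal$ to $\Scal$.
Let $\psi_S\in H^1(S,T_\Scal|_S\otimes K_S)$ be the image of $\psi$.
The class of $\Zcal$ is the Gysin image of $c_1(\Lcal)$, and the Gysin map is dual to the restriction of forms.
Hence the pairing of $\psi$ with $\delta_b(\Zcal)$ equals the pairing of $\psi_S$ with the class of $\Lcal$ in $H^1(S,\Omega_\Scal|_S)$.

To compute $\psi_S$, let $\Ecal'=\Ocal_\Lambda(1)^4\oplus(V\otimes\Ocal_\Lambda)$ be the common kernel of $dy_1,\ldots,dy_c$ in $\Ecal|_\Lambda$, and let $\Kcal'=\Ecal'\cap\Kcal|_\Lambda$.
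The same contraction gives a diagram with exact rows
\[ \begin{array}{ccccccccc}
0&\to&\ext{c+1}\Kcal&\to&\ext{c+1}\Ecal&\to&\ext c\Kcal(d)&\to&0\\
&&\downarrow&&\downarrow&&\downarrow\\
0&\to&\Kcal'(c)&\to&\Ecal'(c)&\to&\Ocal_\Lambda(d+c)&\to&0
\end{array} \]
which commutes up to sign. After twisting by $d-n-2$, the right-hand map sends a cycle representing $\psi$ to $g|_\Lambda$, where $g$ is as in the definition of $\tau$.
The bundle $\Kcal'$ contains $T_\Lambda(-\log S)$, and its natural map to $T_\Scal|_S$ extends the restriction $T_\Lambda(-\log S)\to T_S$.
Therefore $\psi_S$ is, up to sign, the image of the class $[g|_\Lambda]\in H^1(S,T_S\otimes K_S)$ from \eqref{eq:jacobian}.
Its pairing with the class of $\Lcal$ is $\pm\lambda(g|_\Lambda)=\pm\tau(\psi)$.
\end{proof}

We are left with the following statement about polynomials.
\begin{proposition}\label{prop:main}
There is a non-empty Zariski open subset $\Hcal^\circ\subset\Hcal$, invariant under rescaling $\lambda$, such that for all $(F,\lambda)\in\Hcal^\circ$:
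\begin{enumerate}
\item the map $\mu_d$ is surjective;
\item the linear forms $\tau_1,\ldots,\tau_r$ on $H_c$ are linearly independent;
\item $H_{c-1}=0$.
\end{enumerate}
\end{proposition}
\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Proposition~\ref{prop:main}]
Apply Proposition~\ref{prop:green} to $\Hcal^\circ$ and any non-empty Euclidean open subset $U'\subset U$.
By Lemma~\ref{lemma:translation}, every non-trivial integral linear combination of $\Zcal_1,\ldots,\Zcal_r$ satisfies the hypothesis of Proposition~\ref{prop:invariant}.
There are only countably many such combinations. For very general $b\in B^\circ$, the restrictions of the $\Zcal_j$ are therefore linearly independent in $\Griff_1(\Xcal_b)\otimes\QQ$,
and the equation of $\Xcal_b$ lies in $U'$.
\end{proof}

\section{Preparations}\label{sect:preparations}

We need Castelnuovo--Mumford regularity for complexes. In this section, a \emph{complex} is an object of the bounded derived category of coherent sheaves on $\PP$
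whose cohomology sheaves vanish in positive degrees. Tensor products are derived, and $H^q$ denotes hypercohomology.
A complex $P$ is \emph{$k$-regular} if $H^q(P(k-q))=0$ for all $q\ge1$. The usual arguments for sheaves, see \cite[Section~1.8]{lazarsfeld}, carry over as follows.

\begin{lemma}\label{lemma:regular}
Let $P$ be a $k$-regular complex.
\begin{enumerate}
\item $P$ is $(k+1)$-regular, and $H^0(P(k))$ generates the zeroth cohomology sheaf of $P(k)$.
\item If $Q$ is an $l$-regular complex, then $P\otimes Q$ is $(k+l)$-regular.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $k=l=0$. The Koszul complex of the coordinates is a left resolution of $\Ocal(1)$ whose $t$-th term is a sum of copies of $\Ocal(-t)$.
Tensoring it with twists of $P$ shows that $P$ is $1$-regular and that $A_1\otimes H^0(P)\to H^0(P(1))$ is surjective.
By induction, $A_t\otimes H^0(P)\to H^0(P(t))$ is surjective for all $t\ge0$. Taking $t$ large gives (1).

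Consider the exact triangle $P'\to H^0(P)\otimes\Ocal\to P$. By (1), $P'$ has no cohomology sheaves in positive degrees, and the long exact sequence shows that $P'(1)$ is $0$-regular.
For $q\ge1$, the vanishing of $H^q(Q(-q))$ gives an injection
\[ H^q\bigl(P\otimes Q(-q)\bigr)\hookrightarrow H^{q+1}\bigl(P'(1)\otimes Q(-q-1)\bigr)\;. \]
As the hypercohomology of any complex vanishes in degrees above $n+1$, assertion (2) follows by descending induction on $q$, simultaneously for all $0$-regular $P$.
\end{proof}

Let us call a pair $(F,\lambda)\in\Hcal$ \emph{non-degenerate} if $\mu_{d-1}$ is surjective.
In this case, $\mu_d$ is surjective as well, because multiplication by a linear form which does not vanish identically on $\Lambda_j$ is surjective on the groups $H^3(\Lambda_j,\Ocal(k))$.

Furthermore, $V$ then has no base point. Indeed, evaluation at a base point $p$ would be a linear form on $A_d$ of the shape $G\mapsto\sum_j\lambda_j(u_jG)$ with $u_j\in H^0(\Lambda_j,\Ocal(d-4))$.
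Choose a linear form $l$ which vanishes at $p$, but not identically on any $\Lambda_j$. Then $\sum_j\lambda_j(lu_jG')=0$ for all $G'\in A_{d-1}$.
Since the transpose of $\mu_{d-1}$ is injective, all $lu_j$ and hence all $u_j$ vanish, which is absurd.

For a non-degenerate pair, we thus have an exact sequence of vector bundles
\begin{equation}
0\to M\to V\otimes\Ocal\to\Ocal(d)\to0\;, \label{eq:kernel}
\end{equation}
and $H^0(\ext iM(k))$ is the space of $\partial_V$-cycles in $\ext iV\otimes A_k$.
The next result tells us when such a cycle is a boundary.

\begin{proposition}\label{prop:boundary}
Let $(F,\lambda)$ be non-degenerate and let $i\ge0$.
\begin{enumerate}
\item The bundle $\ext iM$ is a quotient of a direct sum of copies of $\Ocal(-i)$.
\item Let $k\ge d+i$ and $z\in H^0(\ext iM(k))$. Suppose that the products
\[ z\lambda_j\in H^3\bigl(\Lambda_j,\ext iM(k-2d)|_{\Lambda_j}\bigr) \]
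vanish for all $j$. Then $z\in\partial_V\bigl(\ext{i+1}V\otimes A_{k-d}\bigr)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $D=\bigoplus_j\Ocal_{\Lambda_j}(-d)[2]$. We may regard $\lambda$ as a morphism $\Ocal(d)\to D[1]$.
By the definition of $V$, its composition with $V\otimes\Ocal\to\Ocal(d)$ is zero.
Hence $\lambda$ factors through the extension class $\eta\colon\Ocal(d)\to M[1]$ of \eqref{eq:kernel}.
We complete the resulting morphism $M\to D$ to an exact triangle
\[ \Mt\to M\to D\;. \]
Then $\Mt$ is a complex with zeroth cohomology sheaf $M$.

We claim that $\Mt$ is $1$-regular. The groups $H^q(D(t))$ vanish unless $q\in\{-2,1\}$, and the map
\[ A_{d+t}/VA_t=H^1(M(t))\to H^1(D(t))=\bigoplus_jH^3(\Lambda_j,\Ocal(t-d)) \]
is induced by $\mu_{d+t}$. It is injective for $t=0$, which gives $H^1(\Mt)=0$. It is surjective for $t=-1$ by non-degeneracy.
Since \eqref{eq:kernel} shows $H^q(M(1-q))=0$ for $q\ge2$, we obtain $H^q(\Mt(1-q))=0$ for $q\ge2$ as well. This proves the claim.
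By Lemma~\ref{lemma:regular}, $M(1)$ is globally generated, and (1) follows.

For (2), we view $\ext iM$ as a direct summand of $M^{\otimes i}$. Let $Q$ be the cone of $\Mt^{\otimes i}\to M^{\otimes i}$.
It is an iterated extension of complexes $\Mt^{\otimes(i-t)}\otimes D^{\otimes t}$ with $1\le t\le i$, so its cohomology sheaves lie in degrees at most $-2$.
We will use twice that a complex has $H^0=0$ if its cohomology sheaves lie in degrees at most $-4$ and are supported on the threefold $\bigcup_j\Lambda_j$.

This observation applies to the terms with $t\ge2$. For $t=1$, we have
\[ H^0\bigl(\Mt^{\otimes(i-1)}\otimes D(k)\bigr)=\bigoplus_jH^2\bigl(\Mt^{\otimes(i-1)}\otimes\Ocal_{\Lambda_j}(k-d)\bigr)=0 \]
by Lemma~\ref{lemma:regular}, because $\Ocal_{\Lambda_j}$ is $0$-regular and $k-d\ge i$.
Therefore $H^0(Q(k))=0$, and $z$ lifts to a class $\tilde z\in H^0(\Mt^{\otimes i}(k))$.

The observation also gives $H^0(D\otimes Q(k-d))=0$, so the map
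\[ H^1\bigl(D\otimes\Mt^{\otimes i}(k-d)\bigr)\to H^1\bigl(D\otimes M^{\otimes i}(k-d)\bigr) \]
is injective. It sends $\lambda\tilde z$ to $(z\lambda_j)_j=0$, whence $\lambda\tilde z=0$. Now consider the exact sequence
\[ H^1\bigl(\Mt^{\otimes(i+1)}(k-d)\bigr)\to H^1\bigl(M\otimes\Mt^{\otimes i}(k-d)\bigr)\to H^1\bigl(D\otimes\Mt^{\otimes i}(k-d)\bigr)\;. \]
The first group vanishes, since $\Mt^{\otimes(i+1)}$ is $(i+1)$-regular and $k-d\ge i$. The second map sends $\eta\tilde z$ to $\lambda\tilde z$.
It follows that $\eta\tilde z=0$, and so $\eta z=0$ in $H^1(M\otimes\ext iM(k-d))$.
By \eqref{eq:kernel}, this means that $z=\sum G_\alpha z_\alpha$ for some $G_\alpha\in V$ and $z_\alpha\in H^0(\ext iM(k-d))$.
As the $z_\alpha$ are $\partial_V$-cycles, we conclude that $z=\partial_V(\sum G_\alpha\wedge z_\alpha)$.
\end{proof}

The last preparation concerns polynomials in four variables. It is the only place where the full strength of the bound $d\ge6n-13=6c-1$ is used.
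As before, $E$ acts on the duals of its graded pieces by transposed multiplication.

\begin{lemma}\label{lemma:contraction}
There exist $\nu_1,\ldots,\nu_c\in E_{d-3}^*$ such that contraction with $(\nu_1,\ldots,\nu_c)$ defines a surjective map
\[ \ext{a+1}\CC^c\otimes E_{d-4-2i}\to\ext a\CC^c\otimes E_{2i+1}^* \]
for all $a,i\ge0$ with $a+i\le c-1$.
\end{lemma}
\begin{proof}
Let $\nu\in E_{d+2c-5}^*$ be integration over the cube $[0,1]^4$. For $1\le\alpha\le c$, put
\[ p_\alpha=x_0^{2\alpha-2}x_1^{2c-2\alpha}\in E_{2c-2}\qquad\text{and}\qquad\nu_\alpha=p_\alpha\nu\;. \]
Our map is the composition of the map induced by $\nu\colon E_{d-4-2i}\to E_{2i+2c-1}^*$ with contraction by $p=(p_1,\ldots,p_c)$. We show that both have injective transposes.

Since $i\le c-1$ and $d\ge6c-1$, the integer $t=(d-4-2i)-(2i+2c-1)$ is non-negative.
For $0\ne u\in E_{2i+2c-1}$, we have $\nu(u\ol ux_0^t)>0$, where $\ol u$ has the complex conjugate coefficients. This settles the first map.

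The transpose of the second map is the exterior product with $p$ on $\ext a(\CC^c)^*\otimes E_{2i+1}$.
With $q=c-a$, it can be identified with the Koszul differential of $p$ on $\ext q\CC^c\otimes E_{2i+1}$.
The module $Z\subset E^c$ of relations among $p_1,\ldots,p_c$ is free, with basis given by the relations $x_0^2p_\alpha=x_1^2p_{\alpha+1}$.
The module of Koszul cycles in $\ext qE^c$ equals $\ext qZ$, because both are reflexive and they agree away from $\{x_0=x_1=0\}$.
The coefficients of a non-zero homogeneous cycle therefore have degree at least $2q\ge2i+2$, and the transpose is injective.
\end{proof}

\section{Proof of Proposition~\ref{prop:main}}\label{sect:proof}

Non-degeneracy is a Zariski open condition on $\Hcal$, and it implies that $\mu_d$ is surjective.
On the set of non-degenerate pairs, the spaces $V$ form a vector bundle.
Hence $H_{c-1}$ is the fibrewise homology of a complex of vector bundles there, and its vanishing is again a Zariski open condition.
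Let $\Hcal^\circ$ be the set of non-degenerate pairs with $H_{c-1}=0$. It is invariant under rescaling $\lambda$.
Steps \ref{step:exist} and \ref{step:vanish} show that it is non-empty, and step~\ref{step:lift} establishes property (2).

\subsection{First step}\label{step:exist}

There exists a non-degenerate pair $(F,\lambda)\in\Hcal$.
\begin{proof}
For a smooth surface of degree $d$ in $\PP^3$ with Jacobian ring $R$, consider the condition that some $\lambda\in R_{2d-4}^*$ induces a surjection $E_{d-1}\to E_{d-3}^*$.
This condition is Zariski open on the surface. By Lemma~\ref{lemma:planes} for $e=d$ and $e=d-1$, it suffices to find one surface which satisfies it.

As in \cite[Section~4]{paulsen}, we take the Fermat surface, for which $R=E/(x_0^{d-1},\ldots,x_3^{d-1})$.
This ring is Gorenstein with socle $R_{4d-8}\cong\CC$. By the theorem of Stanley \cite{stanley} and Watanabe \cite{watanabe},
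$\ell=x_0+x_1+x_2+x_3$ is a strong Lefschetz element, that is, multiplication by any power of $\ell$ has maximal rank in every degree.
In particular, $\ell^{2d-2}\colon R_{d-3}\to R_{3d-5}$ is bijective.
Define $\lambda(g)=g\ell^{2d-4}\in R_{4d-8}$. For $0\ne u\in E_{d-3}=R_{d-3}$, we have $u\ell^{2d-4}\ne0$ in $R_{3d-7}$,
so by Gorenstein duality there is a $G\in E_{d-1}$ with $\lambda(uG)\ne0$. This is the required surjectivity.
\end{proof}

\subsection{Second step}\label{step:lift}

For every non-degenerate pair, $\tau_1,\ldots,\tau_r$ are linearly independent on $H_c$.
\begin{proof}
We claim that every $\psi_c\in\ext cW\otimes A_{2d-4}$ extends to a cycle
\[ \psi=\psi_c+\cdots+\psi_0\in C_c(2d-n-2)\;,\qquad\psi_a\in\ext aW\otimes\ext{c-a}V\otimes A_{2d-n-2+a}\;. \]
We solve the equations $\partial_V\psi_a=-\partial_W\psi_{a+1}$ for $a=c-1,\ldots,0$ in turn. Put $i=c-1-a$, so that $0\le i\le n-3$.
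Since $\partial_V$ and $\partial_W$ are anticommuting differentials, the equations already solved show that $\partial_W\psi_{a+1}$ is a $\partial_V$-cycle. Thus
\[ \partial_W\psi_{a+1}\in\ext aW\otimes H^0\bigl(\ext iM(k)\bigr)\;,\qquad k=3d-5-i\ge d+i\;. \]
By Proposition~\ref{prop:boundary}(1) and the right exactness of $H^3(\Lambda_j,-)$, the group $H^3(\Lambda_j,\ext iM(k-2d)|_{\Lambda_j})$
is a quotient of a sum of copies of $H^3(\Lambda_j,\Ocal(d-5-2i))$. The latter vanishes because $d-5-2i\ge d-2n+1\ge0$.
Proposition~\ref{prop:boundary}(2) now provides $\psi_a$, and the claim follows.

Given $j$, we have $\lambda_j\ne0$ by non-degeneracy. By Lemma~\ref{lemma:planes}, there is a $g\in A_{2d-4}$ with $\lambda_j(g|_{\Lambda_j})=1$ which vanishes on $\Lambda_{j'}$ for all $j'\ne j$.
In coordinates adapted to $\Lambda_j$, we apply the claim to
\[ \psi_c=\frac\partial{\partial y_1}\wedge\cdots\wedge\frac\partial{\partial y_c}\otimes g\;. \]
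The resulting cycle satisfies $\tau_j(\psi)=1$ and $\tau_{j'}(\psi)=0$ for $j'\ne j$.
\end{proof}

\subsection{Third step}\label{step:vanish}

There exists a non-degenerate pair with $H_{c-1}=0$.
\begin{proof}
Let $(F_0,\lambda)$ be non-degenerate, and let $F$ be a general element of the affine space of forms of degree $d$ which agree with $F_0$ on all $\Lambda_j$.
Then $F\in U$, and $(F,\lambda)$ is a non-degenerate pair with the same $V$ and $M$.

We first show that for $a+i=c-1$ with $a,i\ge0$, the map
\begin{equation}
\ext{a+1}W\otimes A_{d-4-2i}\to\bigoplus_{j=1}^r\ext aW\otimes H^3(\Lambda_j,\Ocal(-5-2i))\;,\qquad w\mapsto\bigl((\partial_Ww)\lambda_j\bigr)_j \label{eq:onto}
\end{equation}
is surjective. Since $d-4-2i\ge d-2n+2$, Lemma~\ref{lemma:planes} allows us to treat each $j$ separately.
For fixed $j$, surjectivity is an open condition on $F$, so one example in our affine space suffices.

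In adapted coordinates, take $F=F_0+\sum_\alpha y_\alpha G_\alpha$, where the $G_\alpha\in A_{d-1}$ vanish on $\Lambda_{j'}$ for all $j'\ne j$.
By Lemma~\ref{lemma:planes}, the restrictions of the $\frac{\partial F}{\partial y_\alpha}$ to $\Lambda_j$ can be prescribed arbitrarily in this way.
By non-degeneracy, we can thus arrange that $\frac{\partial F}{\partial y_\alpha}\lambda_j=\nu_\alpha$, with $\nu_1,\ldots,\nu_c$ as in Lemma~\ref{lemma:contraction}.
The derivatives of $F$ with respect to $x_0,\ldots,x_3$ annihilate $\lambda_j$.
Hence, after restricting to $\Lambda_j$ and writing $W=\CC^4\oplus\CC^c$, the $j$-th component of \eqref{eq:onto} becomes a direct sum of copies of the maps
\[ \ext{a'+1}\CC^c\otimes E_{d-4-2i}\to\ext{a'}\CC^c\otimes E_{2i+1}^* \]
with $a'\le a$. These are surjective by Lemma~\ref{lemma:contraction}.

Now let $z\in C_{c-1}(2d-n-2)$ be a non-zero cycle, and let $a$ be the largest integer such that $z$ has a non-zero component $z_a$ involving $\ext aW$.
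Put $i=c-1-a$. By maximality, $\partial_Vz_a=0$, so
\[ z_a\in\ext aW\otimes H^0\bigl(\ext iM(k)\bigr)\;,\qquad k=2d-5-i\;. \]
Choose a surjection $\Ocal(-i)^N\to\ext iM$ as in Proposition~\ref{prop:boundary}(1). For every $j$, it induces a surjection
\[ H^3(\Lambda_j,\Ocal(-5-2i))^N\to H^3\bigl(\Lambda_j,\ext iM(k-2d)|_{\Lambda_j}\bigr)\;. \]
Using $N$ copies of \eqref{eq:onto}, we therefore find an element
\[ w\in\ext{a+1}W\otimes H^0\bigl(\ext iM(d-4-i)\bigr)\subset C_c(d-n-2) \]
such that $(z_a-\partial_Ww)\lambda_j=0$ for all $j$. Note that $\partial w=\partial_Ww$.
We have $k\ge d+i$, because $i\le n-3$ and $d\ge2n-1$. So Proposition~\ref{prop:boundary}(2) gives
\[ z_a-\partial_Ww=\partial_Vw'\qquad\text{for some}\quad w'\in\ext aW\otimes\ext{i+1}V\otimes A_{d-5-i}\subset C_c(d-n-2)\;. \]
The cycle $z-\partial(w+w')$ only involves $\ext{a'}W$ with $a'<a$. By induction on $a$, it follows that $z$ is a boundary.
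\end{proof}

This completes the proof of Proposition~\ref{prop:main}, and with it the proof of Theorem~\ref{thm:main}.

\begin{remark}
The first two steps only depend on the surfaces $S_j$ and the classes $\lambda_j$, whereas the third step uses that the normal derivatives of $F$ along the $\Lambda_j$ are general.
Some genericity of $X$ is indeed needed for the cycles to be non-torsion. For example, let $n=3$ and $F=f(x_0,\ldots,x_3)+y_1^d$.
Then $S=X\cap\{y_1=0\}$ is the ramification locus of a cyclic cover $\pi\colon X\to\PP^3$,
and every divisor $Z$ of degree zero on $S$ satisfies $dZ=\pi^*\pi_*Z=0$ in $\CH_1(X)$.
\end{remark}

\end{document}
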